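\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,indentfirst}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tors}{\mathrm{tors}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title{Non-positively curved orbifolds have linear complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Gromov's linear bound on Betti numbers from analytic manifolds of
non-positive curvature to orbifolds, in a homotopical form. If $\G$ is a
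lattice, possibly with torsion, of an analytic Hadamard $n$-manifold $X$ with
curvature in $[-1,0]$ and no Euclidean factor, then $X$ is equivariantly
dominated by a proper $\G$-complex with at most $C(n)\vol(X/\G)$ orbits of
cells. This bounds the Betti numbers of $X/\G$ and of $\G$ over every field,
and the number of relations of $\G$.

In pinched negative curvature and dimension at least $4$, we also obtain
linear bounds for the length of a presentation and for the logarithm of the
torsion in homology. It follows that the number of hyperbolic $n$-orbifolds
of volume $\leq V$ grows like $V^{\Theta(V)}$.
\end{abstract}

\section{Introduction}

Let $X$ be a Hadamard manifold of dimension $n\geq 2$ with sectional curvature
in $[-1,0]$. We call $X$ {\it admissible} if it is real analytic and has no
Euclidean de Rham factor, or if its curvature is negative. The main examples
are the symmetric spaces of non-compact type. A {\it lattice} is a discrete
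group $\G\leq\Isom(X)$ for which the orbifold $X/\G$ has finite volume.

Gromov proved that when $\G$ is torsion-free, the Betti numbers of $X/\G$ are
bounded linearly by its volume (see \cite{BGS}). In this paper we remove the
assumption that $\G$ is torsion-free. In particular we prove the following
statement, which Kapon and Slutsky \cite{KS} point to as the likely completion
of Gromov's theorem.

\begin{conj}\label{conj}
There is a constant $C(n)$ such that for every lattice $\G$ of an admissible
$n$-manifold $X$, and every field $\mathbb F$,
$$
 \sum_k\dim H_k(X/\G;\mathbb F)\leq C(n)\,\vol(X/\G).
$$
\end{conj}

Passing to a manifold cover does not give this. The index of a torsion-free
subgroup, when there is one, is at least the order of any finite subgroup of
$\G$, and these orders are not bounded in terms of $n$.

In \cite{Sa}, Samet proved \ref{conj} in negative curvature and characteristic
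zero. In \cite{KS} it is proved in negative curvature over every field. For
lattices of symmetric spaces of any rank, Gelander \cite{Ge3} proved a linear
bound on the number of generators, which gives the case $k=1$.

For arithmetic manifolds more is known. Gelander showed in \cite{Ge1} (see
also \cite{Ge2}) that a non-compact one is homotopy equivalent to a simplicial
complex of bounded degree and linear size, and Fr\k{a}czyk, Hurtado and
Raimbault \cite{FHR} settled the compact case. The idea of \cite{Ge1} is that
the short elements at a point generate a virtually nilpotent group, so that
their displacement functions can be increased simultaneously. The resulting
flow carries the manifold into its thick part, which is described by the nerve
of a cover by few balls. We apply this idea to every stratum of an orbifold.

Our second subject is counting. By Wang's theorem \cite{Wa}, an irreducible
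symmetric space other than $\Hy^2$ and $\Hy^3$ has finitely many conjugacy
classes of lattices of covolume $\leq V$. The theorem allows torsion and is
not quantitative.

In \cite{BGLM} the number of hyperbolic $n$-manifolds of volume $\leq V$,
$n\geq4$, is shown to lie between $V^{cV}$ and $V^{CV}$ for large $V$. The
upper bound was extended to other locally symmetric manifolds in \cite{Ge2},
and to homotopy types of negatively curved manifolds in \cite{BGSa}, where the
torsion in homology is bounded as well. For arithmetic lattices in simple Lie
groups, with or without torsion, the bound $V^{CV}$ is proved in \cite{BGLS}.
Senska \cite{Se} bounded the torsion in the homology of hyperbolic orbifolds,
with constants which depend on the orders of the finite subgroups.

For simple Lie groups this leaves the non-arithmetic lattices with torsion,
all of which have rank one. We settle this case. In particular the number
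$L_n(V)$ of conjugacy classes of lattices of $\Hy^n$, $n\geq 4$, with covolume
$\leq V$ satisfies
$$
 c_nV\log V\leq\log L_n(V)\leq C_nV\log V
$$
for large $V$. Our bounds on torsion in homology need no assumption on finite
subgroups or on short geodesics.

\section{Statements and proofs}

A $\G$-space $A$ is {\it dominated} by a $\G$-space $K$ if there are
$\G$-maps $A\to K\to A$ whose composition is $\G$-homotopic to the identity.
The main theorem is the following.

\begin{thm}\label{thm1}
There is a constant $C=C(n)$ such that if $\G$ is a lattice of covolume $V$ of
an admissible $n$-manifold $X$, then $X$ is dominated by a $\G$-CW complex
with finite stabilizers and at most $CV$ orbits of cells.
\end{thm}

\begin{cor}\label{cor1}
Conjecture \ref{conj} holds. Moreover, $\G$ has a presentation with at most
$C(n)V$ generators and relations, and
$$
 \dim H_k(\G;W)\leq C(n,k)\,V\dim W
$$
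for every finite dimensional representation $W$ of $\G$ over any field.
\end{cor}

In pinched negative curvature we can also control the size of the relations.

\begin{thm}\label{thm2}
Let $n\geq4$ and $0<a\leq1$. Suppose that $X$ has curvature in $[-1,-a^2]$,
and let $\G$ be a lattice of covolume $V$. Then:

(i) $\G$ has a presentation in which the number of generators plus the sum of
the lengths of the relators is at most $C(n,a)V$.

(ii) For every $k$, both $\log|H_k(X/\G;\Z)_\tors|$ and
$\log|H_k(\G;\Z)_\tors|$ are at most $C(n,a,k)V$.
\end{thm}

\begin{cor}\label{cor2}
For $V\geq2$, the groups as in \ref{thm2} with covolume $\leq V$ fall into at
most $V^{CV}$ isomorphism classes, where $C=C(n,a)$. A symmetric space of rank
one and dimension $\geq4$ has at most $V^{CV}$ conjugacy classes of lattices
of covolume $\leq V$.
\end{cor}

\begin{rem}
Gromov's graph manifolds show that \ref{thm1} fails for general smooth metrics
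of non-positive curvature (see \cite{BGS}). Triangle groups and Dehn fillings
show that \ref{thm2} fails in dimensions $2$ and $3$. In \ref{thm1} we obtain
a domination, and do not claim a homotopy equivalence.
\end{rem}

\begin{rem}
Besides the scheme of \cite{Ge1}, we borrow the following. The function used
in \ref{retract} is a relative version of the Morse function of \cite{Ge3}.
Stable isometries, and the comparison of a singular submanifold with a larger
one by moving along normal geodesics, come from \cite{BGS} and were adapted to
finite groups in \cite{Sa}. Lemma \ref{fibres}(b) is a homotopical form of the
bound of \cite{KS} on the homology of spherical quotients, and starts, as they
do, from Jordan's theorem. We give proofs of the versions we need.
\end{rem}

Here is the plan. We stratify $X$ by the minimal sets of short elements. Every
open stratum flows into its own thick part, and is therefore dominated by the
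product of a nerve and a flat. The thick parts of all the strata together are
covered by $CV$ orbits of balls, because a thick point of a stratum is the
projection of a thick point of a larger one. We then put $X$ together from
the open strata and their normal sphere bundles. Since we ask only for a
domination, neither the boundaries of the thick parts nor the gluing maps have
to be controlled.

For \ref{thm2} we cover the whole orbifold, except for its cusps, by balls of
a fixed radius. We show that the number of balls with more than $t$ short
elements is at most $CVt^{-\lambda}$, while a ball with $t$ short elements
contributes only a power of $\log t$ to the presentation.

\medskip

Throughout, $C$ denotes constants which depend only on $n$ (later also on $a$)
and may change from line to line. By {\it packing} we mean the consequence of
volume comparison that a $t$-separated subset of an $R$-ball has boundedly
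many points. The bound depends only on $n$ and $R/t$ if $R\leq 1$, and is at
most $Ce^{nR}$ if $t=1$.

For $\g\in\G$ put
$$
 d_\g(x)=d(x,\g x),\qquad |\g|=\inf d_\g,\qquad \Min(\g)=\{d_\g=|\g|\}.
$$
The element $\g$ is semisimple if $\Min(\g)\neq\emptyset$, and parabolic
otherwise. We use the following facts freely (see \cite{BGS} and \cite{BH},
II.6). The function $d_\g$ is convex and $2$-Lipschitz, and
$d_{\g\g'}\leq d_\g+d_{\g'}$. The projection $\pi_Z$ to a closed convex set
$Z$ is $1$-Lipschitz, so $d_\g\circ\pi_Z\leq d_\g$ when $\g Z=Z$. For
$k\geq1$ we have $\Min(\g)\subset\Min(\g^k)$, and $\g^k$ is parabolic if $\g$
is. If $\g$ is hyperbolic then $\Min(\g)=W\times\R$, with $\g$ translating the
second factor; an isometry commuting with $\g$ acts there by an isometry of
$W$ times a translation. An isometry of a Hadamard manifold with constant
displacement is a translation of the Euclidean de Rham factor.

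Admissibility enters only through two properties:

\smallskip
(A1) If $d_\g$ is constant on a non-trivial segment, then it is constant on
the whole geodesic.

(A2) $\Min(\g)\neq X$ for $\g\neq1$.
\smallskip

\noindent
In the analytic case (A1) holds since $d_\g^2$ is analytic. In negative
curvature such a segment is fixed by $\g$ or lies on its axis. Property (A2)
holds since there is no Euclidean factor. By (A1), every non-empty
intersection of sets $\Min(\g)$ is a complete totally geodesic submanifold.

Let $\G_t(x)=\langle\g\in\G:d_\g(x)\leq t\rangle$. The Margulis lemma
(\cite{BGS}, \S\S8--9) provides $0<\ep\leq1/2$ and $m\geq2$, depending only on
$n$, such that $\G_{2\ep}(x)$ has a normal nilpotent subgroup of index
$\leq m$. We call a subgroup of some $\G_{2\ep}(x)$ {\it small}; it has the
same property. By the theorems of Jordan and Mal'cev (see \cite{We}) there is
$J=J(n)$ such that every finite or nilpotent subgroup of $O(n)$ has a normal
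abelian subgroup of index $\leq J$. Set
$$
 M=m!\,J!,\qquad q=M^n,\qquad b=m!\,(2^n)!.
$$
Call $\g$ {\it stable} if $\Min(\g)=\Min(\g^M)$. Then also
$\Min(\g)=\Min(\g^{m!})$. Parabolic elements are stable, and so is $1$.
Looking at the dimensions of the sets $\Min(\g^{M^j})$, we see that every $\g$
has a stable power $\g^k$ with $1\leq k\leq q$.

The first lemma supplies the direction of the flow.

\begin{lem}\label{direction}
Let $H=\langle S\rangle$ be small, let $N$ be a normal nilpotent subgroup of
index $\leq m$, and let $Z$ be the intersection of the sets $\Min(\g)$ over
the semisimple $\g\in N$.

(a) $Z$ is non-empty and $H$-invariant, and $Z\subset\Min(\g)$ for every
stable semisimple $\g\in H$.

(b) For every $x\in X$, either $x\in\Min(\g)$ for all $\g\in N$, or there is
$z\in Z$ such that $d_s(z)\leq d_s(x)$ for all $s\in S$, with at least one
strict inequality.
\end{lem}

\begin{proof}
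(a) We show that $Z=Z(N)$ is non-empty for every nilpotent $N\leq\G$, by
induction on the nilpotency class. If $s\in N$ is semisimple, then $\Min(s)$
contains a non-empty closed convex $N$-invariant set $Z_s$. Indeed, take
$\Min(s)$ if $N$ is abelian, and otherwise take $Z(\langle s,[N,N]\rangle)$;
this subgroup is normal and has smaller class. Projecting any point
successively to $Z_{s_1},\ldots,Z_{s_k}$ gives a point of
$\bigcap\Min(s_i)$. So all finite intersections are non-empty, and one of
least dimension equals $Z$. The other assertions hold because $N$ is normal
and contains all $m!$-th powers.

(b) Assume that there is no such $z$. Let $Z_1\subset Z$ be non-empty, closed,
convex and $H$-invariant, and let $z=\pi_{Z_1}(x)$. We claim that
\begin{equation}\label{same}
 d_h(z)=d_h(x)\quad\textrm{for all }h\in H.
\end{equation}
We may suppose $z\neq x$. For $s\in S$ the convex function $d_s$ attains its
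minimum on $[z,x]$ at $z$, and $d_s(z)=d_s(x)$ by assumption. It is therefore
constant on $[z,x]$, and by (A1) on the whole geodesic. Hence every $d_h$ is
bounded, and so constant, on this geodesic.

Taking $Z_1=Z$ we get $x\in Z$. It remains to show that $N$ has no parabolic
element. Otherwise, choose a parabolic $p$ in the first term $N_i$ of the
upper central series which contains one. Write $Z=Z'\times E$, with $E$ the
Euclidean de Rham factor, and $x=(x',e)$. The elements of $N_{i-1}$ have
constant displacement on $Z$, so they act trivially on $Z'$. Thus the actions
of $N_i$ and $N$ on $Z'$ commute. The isometry $p'$ induced by $p$ on $Z'$ is
parabolic, since isometries of $E$ are semisimple. Its $H$-conjugates are
finite in number and commute with each other. Fix $|p'|<t<d_{p'}(x')$, and let
$Z_1'$ be the set of points of $Z'$ which each of these conjugates moves by at
most $t$. It is closed, convex and $H$-invariant, and successive projections
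show that it is non-empty. For $Z_1=Z'_1\times E$ we get $d_p(z)<d_p(x)$,
contradicting (\ref{same}).
\end{proof}

\begin{cor}\label{common}
Let $S\subset\G$ consist of elements with $|s|\leq2\ep$, and suppose that
$Y=\bigcap_{s\in S}\Min(s)$ is non-empty. Then $Y\subset\Min(\g)$ for every
stable $\g\in\langle S\rangle$. If the elements of $S$ are stable, they
preserve $Y$.
\end{cor}

\begin{proof}
The group $\langle S\rangle$ is small, and the first alternative of
\ref{direction}(b) holds at each point of $Y$. So $Y\subset\Min(\g^{m!})$ and
$Y\subset Z$. If the elements of $S$ are stable, then $Y=Z$ by
\ref{direction}(a).
\end{proof}

The elements of a small group need not commute, but they nearly preserve each
other's minimal sets.

\begin{lem}\label{few}
Let $H$ be small.

(a) If $s\in H$ is stable and $h\in H$, then $h^b$ preserves $\Min(s)$.

(b) In negative curvature, the stable semisimple elements of $H$ have at most
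$2^n+1$ different minimal sets.
\end{lem}

\begin{proof}
Let $N,Z$ be as in \ref{direction} and fix $o\in Z$. Consider a family of
stable semisimple elements $s\in H$ for which the point $s^{m!}o$ is the same.
We claim that they have at most $2^n$ minimal sets.

The elements $s^{m!}\in N$ either all fix $o$, or all translate the same
geodesic through $o$. The group they generate acts orthogonally on $T_oX$, by
the differential followed by parallel transport back along this geodesic. Call
this representation $\rho$. Its image is nilpotent, so the maps $\rho(s^M)$
commute. They have a common complex eigenbasis, and hence at most $2^n$ fixed
subspaces. Suppose that $\rho(s_1^M)$ and $\rho(s_2^M)$ have the same fixed
subspace, and let $x=\exp_o(v)\in\Min(s_1^M)$. As $s_1^M$ is a translation (or
the identity) on its minimal set, $v$ is fixed by $\rho(s_1^M)$, hence by
$\rho(s_2^M)$. So $s_2^Mx=s_1^Mx$. Since $|s_1^M|=|s_2^M|$, we get
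$x\in\Min(s_2^M)$. By symmetry and stability $\Min(s_1)=\Min(s_2)$, which
proves the claim.

(a) We may assume that $s$ is semisimple. Then $s^{m!}$ acts on $Z$ as the
translation by a vector $v$ of its Euclidean factor. Let $A$ be the linear
part of $g\in N$ on this factor. Since $N$ is nilpotent, $(A-1)^kv=0$ for some
$k$, and since $A$ is orthogonal, $Av=v$. So the claim applies to the
$N$-conjugates of $s$, and the $N$-orbit of $\Min(s)$ has at most $2^n$
members. Now use $h^{m!}\in N$.

(b) The claim applies to the stable elliptic elements. The axis of a
hyperbolic $s\in H$ contains the $s$-invariant convex set $Z$, so it equals
$Z$.
\end{proof}

Let $\|\g\|_x$ be the maximum of $d_\g$ on the closed unit ball around $x$.

\begin{lem}\label{norm}
(a) For $R\geq1$ and $\delta>0$ there is an integer $L(R,\delta)$, depending
also on $n$, such that $\{\g:d_\g(x)\leq R\}$ can be divided into
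$L(R,\delta)$ classes, with $d_{\g^{-1}\g'}\leq\delta$ on $B(x,R)$ whenever
$\g,\g'$ are in the same class.

(b) If $x\in\Min(\g^k)$ and $\|\g\|_x\leq1/(2k)$, then $\Min(\g)=\Min(\g^k)$.
\end{lem}

\begin{proof}
(a) Take a $\delta/4$-net in $B(x,R)$ and a partition of $B(x,2R)$ into sets
of diameter $\leq\delta/2$, both of bounded size. Classify $\g$ by the sets to
which it sends the points of the net.

(b) Write $\Min(\g^k)=W\times\R$, or $\Min(\g^k)=W$ in the elliptic case. The
isometry $\g'$ induced by $\g$ on $W$ satisfies $\g'^k=1$. The circumcenter of
the orbit of the $W$-coordinate of $x$ is a fixed point within $1/2$ of that
coordinate. If $\g'\neq1$, it rotates some tangent vector at this fixed point
by an angle at least $2\pi/k$. The point at distance $1/2$ in that direction
is then moved by at least $\sin(\pi/k)\geq2/k$, a contradiction. So $\g'=1$.
\end{proof}

\begin{defn}[The strata and their thick points]
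Let
$$
 \Delta=\{\g\in\G:\g\textrm{ is stable and }|\g|\leq\ep\}.
$$
A {\it stratum} is a non-empty intersection of sets $\Min(\g)$ with
$\g\in\Delta$. In particular $X=\Min(1)$ is a stratum. For a stratum $Y$ put
$$
 \Delta_Y=\{\g\in\Delta:Y\subset\Min(\g)\},\qquad
 Y^\circ=Y\setminus\bigcup_{\g\in\Delta\setminus\Delta_Y}\Min(\g).
$$
Let $\G_Y$ be the stabilizer of $Y$, and $F_Y$ its pointwise stabilizer. A
point $y\in Y$ is {\it $\delta$-thick in $Y$} if $Y\subset\Min(\g)$ for every
$\g\in\G$ with $\|\g\|_y\leq\delta$.
\end{defn}

As $\G$ is discrete, the sets $\Delta_Y$ are finite and the strata form a
locally finite $\G$-invariant family.

\begin{lem}\label{push}
For every $\delta>0$ there is $0<\delta^+\leq\ep$, depending only on $n$ and
$\delta$, with the following property. If $y$ is $\delta$-thick in a stratum
$Y\neq X$, then there are a stratum $Y^+\supsetneq Y$, a point $z$ which is
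$\delta^+$-thick in $Y^+$, and $s\in\Delta$, such that
$$
 Y=Y^+\cap\Min(s),\qquad d_s(z)=2\ep,\qquad y=\pi_Y(z).
$$
\end{lem}

\begin{proof}
Let $Y^+$ be minimal among the strata which strictly contain $Y$. The finite
set $S=\Delta_Y\setminus\Delta_{Y^+}$ is non-empty, and $Y^+\cap\Min(s)=Y$ for
each $s\in S$. Take a ray in $Y^+$ which starts at $y$ orthogonally to $Y$.
Along it each $d_s$, $s\in S$, is convex and non-constant, and starts at its
minimum $|s|\leq\ep$. So it tends to infinity. Choose $z$ on the ray with
$\min_{s\in S}d_s(z)=2\ep$, and let $s$ attain this minimum.

Put $L=L(1,\delta)$ and $\delta^+=\ep/(bLq)$, and suppose that
$\|\g\|_z\leq\delta^+$. The group generated by $\Delta_{Y^+}$, $s$ and $\g$ is
small, so $\g^b$ preserves $Y$ by \ref{few}(a). Hence
$d_{\g^b}(y)\leq d_{\g^b}(z)\leq b\delta^+$. Applying \ref{norm}(a) to
$1,\g^b,\ldots,\g^{bL}$, we find $1\leq j\leq L$ with
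$\|\g^{bj}\|_y\leq\delta$, and therefore $Y\subset\Min(\g^{bj})$. Passing to a
stable power, we obtain $k\leq bLq$ such that $\g^k$ is stable,
$Y\subset\Min(\g^k)$, and $d_{\g^k}(z)\leq\ep$. Thus $\g^k\in\Delta_Y$, while
$\g^k\notin S$ by the choice of $z$. So $Y^+\subset\Min(\g^k)$, and
$\Min(\g^k)=\Min(\g)$ by \ref{norm}(b).
\end{proof}

A {\it piece} is a pair $(Y,Q)$, where $Y$ is a stratum and $Q\subset Y$ has
diameter $\leq1$.

\begin{prop}\label{count}
For every $\delta>0$ there is a list of at most $C(n,\delta)V$ pieces such
that, whenever $y$ is $\delta$-thick in a stratum $Y$, there are $\g\in\G$ and
a piece $(\g Y,Q)$ in the list with $\g y\in Q$.
\end{prop}

\begin{proof}
We argue by downward induction on $\dim Y$, for all $\delta$ at once. If $y$
is $\delta$-thick in $X$, then by (A2) and \ref{norm}(a) at most $L(1,\delta)$
elements move $y$ by $\leq1$. So the image of $B(y,1/4)$ in $X/\G$ has volume
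bounded below. A maximal $1/2$-separated set of images of such points has at
most $C(n,\delta)V$ members, and we take the $1/2$-balls around their lifts.

Suppose that the strata of dimension $>d$ have been treated. Let $(Y^+,Q)$ be
a piece in their list for $\delta^+$ which contains a point $z_0$ that is
$\delta^+$-thick in $Y^+$. We claim that there are at most $L(3,\delta^+)$
sets $Y^+\cap\Min(s)$ with $s\in\Delta$ and $d_s(z_0)\leq3$. Indeed, let
$s,s'$ lie in the same class of \ref{norm}(a), and put $\tau=s^{-1}s'$. Then
$|\tau|\leq\ep$ and $Y^+\subset\Min(\tau)$. Corollary \ref{common}, applied to
$\{s,\tau\}$, gives $Y^+\cap\Min(s)\subset\Min(s')$, and the claim follows by
symmetry.

For every $d$-dimensional stratum $Y$ among these sets, take the piece
$(Y,\pi_Y(Q))$. By \ref{push} these pieces suffice for dimension $d$.
\end{proof}

We can now carry out the retraction inside each stratum.

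\begin{prop}\label{retract}
For every stratum $Y$ there is a $\G_Y$-equivariant deformation retraction of
$Y^\circ$ onto a set $T_Y$ on which $d_\g\geq|\g|+\ep/2$ for all
$\g\in\Delta\setminus\Delta_Y$. The points of $T_Y$ are $\delta_0$-thick in
$Y$, where $\delta_0=\ep/(4q)$.
\end{prop}

\begin{proof}
Choose a smooth $f:(0,\infty)\to[0,\infty)$ which tends to infinity at $0$,
has negative derivative on $(0,\ep)$, and vanishes on $[\ep,\infty)$. The sum
$$
 \psi(x)=\sum_{\g\in\Delta\setminus\Delta_Y}f\big(d_\g(x)-|\g|\big)
$$
is locally finite, and defines a smooth $\G_Y$-invariant function on
$Y^\circ$.

Let $0<\eta<\ep$. The set $\{\psi\leq f(\eta)\}$ is closed in $Y$, and on it
$d_\g\geq|\g|+\eta$ for all $\g\in\Delta\setminus\Delta_Y$. Let $y$ belong to
it and let $\|\g\|_y\leq\eta/(2q)$. A stable power $\g^k$, $k\leq q$, moves $y$
by at most $\eta/2$, so it lies in $\Delta_Y$. By \ref{norm}(b),
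$Y\subset\Min(\g)$. Thus $y$ is $\eta/(2q)$-thick in $Y$. It follows from
\ref{count} that every sublevel set of $\psi$ is compact modulo $\G_Y$.

Now let $\psi(x)>0$, and let $S'$ be the set of elements which contribute to
$\psi(x)$. They move $x$ by less than $2\ep$, so \ref{direction} applies to
$S=S'\cup\Delta_Y$, and $Z\subset Y$. The first alternative of
\ref{direction}(b) is impossible, since
$x\notin\Min(\g)=\Min(\g^{m!})$ for $\g\in S'$. Let $z\in Y$ be given by the
second. The strict inequality occurs for an element of $S'$, since the
elements of $\Delta_Y$ have constant displacement on $Y$. By convexity, along
the geodesic from $z$ through $x$ all the functions $d_\g$, $\g\in S'$, have
non-negative derivative at $x$, and one has positive derivative. Hence the
gradient of $\psi$ in $Y$ does not vanish at $x$.

The flow of $-\nabla\psi/|\nabla\psi|^2$ therefore retracts $Y^\circ$ onto
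$T_Y=\{\psi\leq f(\ep/2)\}$.
\end{proof}

We need some bookkeeping for dominations. Let $w(t)$ be either $1$ or
$1+\log t$; the second choice is used only for \ref{thm2}(ii). For a
$G$-space $A$, let $c_G(A)$ be the infimum, over the $G$-CW complexes with
finite stabilizers which dominate $A$, of the sum of $w(|G_e|)$ over the
orbits of cells $e$. For $G\leq G'$ we have
$c_{G'}(G'\times_GA)\leq c_G(A)$.

\begin{lem}\label{glue}
If $B$ is the double mapping cylinder of $G$-maps $A_1\leftarrow A_0\to A_2$,
then $c_G(B)\leq c_G(A_0)+c_G(A_1)+c_G(A_2)$. In particular, attaching
$\Phi\times D^i$ along $\Phi\times S^{i-1}$ increases $c_G$ by at most
$3c_G(\Phi)$.
\end{lem}

\begin{proof}
Choose dominations $A_j\to K_j\to A_j$. Let $K$ be the double mapping cylinder
of cellular approximations to the compositions $K_0\to A_0\to A_j\to K_j$,
$j=1,2$. The relevant squares commute up to homotopy, so we obtain maps
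$B\to K\to B$. Their composition is induced by $G$-homotopy equivalences of
the three spaces $A_j$, and so it is a $G$-homotopy equivalence. Thus $K$
dominates $B$. For the last assertion, give $S^{i-1}$ two cells.
\end{proof}

\begin{lem}\label{fibres}
Let $k\leq n$.

(a) Every crystallographic group of $\R^k$ preserves a cell structure with at
most $C$ orbits of cells, each fixed pointwise by its stabilizer, which has
order at most $C$.

(b) If a finite group $F$ acts orthogonally on $\R^k$, then
$c_F(S^{k-1})\leq Cw(|F|)$.
\end{lem}

\begin{proof}
(a) By Bieberbach's theorems there are finitely many such groups up to affine
conjugacy, and each has an invariant triangulation.

(b) We have to bound the number of orbits of cells, so we may assume that
$F\leq O(k)$. Let $A$ be a normal abelian subgroup of index $\leq J$. On each
isotypic component of $\R^k$, the group $A$ acts either by signs, or by
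scalars for a complex structure which is determined up to sign. Let
$\mathbb T$ be the product of the scalar circles of the components of the
second kind. It is normalized by $F$, and $G=F\mathbb T$ has at most $2^kJ$
components.

There are finitely many such tori up to conjugacy. The normalizer of
$\mathbb T$, modulo $\mathbb T$, is a compact Lie group, and so has finitely
many conjugacy classes of subgroups of any given order. Hence there are
finitely many possibilities for $G$ up to conjugacy. For each of them
$S^{k-1}$ is a finite $G$-CW complex \cite{Il}.

By \ref{glue} it remains to consider the action of $F$ on a $G$-orbit. The
orbit is a union of at most $2^kJ$ flat tori. The action of the stabilizer in
$F$ of one of them lifts to a crystallographic group, so (a) applies.
\end{proof}

\begin{prop}\label{model}
For every stratum $Y$ there are points $y_1,\ldots,y_{\nu_Y}\in T_Y$, whose
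$\G_Y$-orbits are at mutual distance $\geq\ep/20$, such that
$$
 c_{\G_Y}(Y^\circ)\leq C\nu_Y\,w(|F_Y|).
$$
The sum of the numbers $\nu_Y\geq1$, over representatives of the $\G$-orbits
of strata, is at most $CV$.
\end{prop}

\begin{proof}
By \ref{common} the elements of $\Delta_Y$ preserve $Y$, so they act on it by
translations. Let $E$ be the span of their translation vectors. We get a
$\G_Y$-invariant splitting $Y=Y'\times E$. A stratum contained in $Y$ is also
preserved by $\Delta_Y$. Being complete and totally geodesic, it is a union of
fibers $\{y'\}\times E$. Hence $Y^\circ=U\times E$ for an open set
$U\subset Y'$. By \ref{retract}, the projection $T'$ of $T_Y$ to $Y'$ is at
distance $\geq\ep/4$ from $Y'\setminus U$.

Let $\Lambda$ be the kernel of the action of $\G_Y$ on $Y'$, and let
$y=(y',e)\in T_Y$. We claim that at most $C$ elements of $\G_Y/\Lambda$ move
$y'$ by $\leq1$. The orbits of $\langle\Delta_Y\rangle\leq\Lambda$ are
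$n\ep$-dense in $E$, so these elements have representatives which move $y$ by
$\leq n+1$. By \ref{norm}(a) it is enough to show that every $\tau\in\G_Y$
with $\|\tau\|_y\leq\delta_0$ lies in $\Lambda$. Such a $\tau$ is a
translation of $Y$, since $y$ is thick, and a stable power of it lies in
$\Delta_Y$. So it translates along $E$, as required.

Put $t=\ep/20$. Choose a maximal family $y_i\in T_Y$ whose projections $y_i'$
have $\G_Y$-orbits at mutual distance $\geq t$. By packing, each piece in the
list of \ref{count} for $\delta_0$ accounts for at most $C$ of these points.
This gives $\sum\nu_Y\leq CV$.

The open $t$-balls of $Y'$ around the points of $\bigcup\G_Yy_i'$ cover $T'$.
By the claim and by packing, their nerve has bounded degree. Its barycentric
subdivision $\mathcal N$ is thus a $\G_Y$-CW complex with at most $C\nu_Y$
orbits of cells. An invariant partition of unity gives an equivariant map
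$T'\to\mathcal N$, and centers of mass give an equivariant map
$\mathcal N\to Y'$. The image of the latter is within $2t$ of $T'$, hence in
$U$. The composition moves points by at most $t$, so it is homotopic in $U$,
along geodesics, to the inclusion. Together with \ref{retract}, this shows
that $\mathcal N\times E$ dominates $Y^\circ$.

The stabilizer $G$ of a cell of $\mathcal N$ fixes a point of $Y'$, and
contains $\Lambda$ with index $\leq C$. So it acts on $E$ through a
crystallographic group, with kernel of order $\leq C|F_Y|$. By
\ref{fibres}(a), $c_G(E)\leq Cw(|F_Y|)$. Now apply \ref{glue} to each orbit of
cells of $\mathcal N$.
\end{proof}

Let $S(Y^\circ)$ be the unit normal bundle of $Y^\circ$ in $X$. If $K$
dominates $Y^\circ$, then by the covering homotopy property the pull-back of
this bundle to $K$ dominates $S(Y^\circ)$. Over a cell with stabilizer $F$,
the pull-back is the product of the cell and an orthogonal $F$-sphere. So
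\ref{glue} and \ref{fibres}(b) give
$c_{\G_Y}(S(Y^\circ))\leq C\nu_Yw(|F_Y|)$.

Let $X^d$ be the complement of the strata of dimension $<d$. Then $X^0=X$ and
$X^n=X^\circ$. The sets $Y^\circ$ with $\dim Y=d$ are disjoint, and their
union is a closed invariant submanifold of $X^d$. For $d<n$, an invariant
tubular neighborhood shows that $X^d$ is $\G$-homotopy equivalent to the
double mapping cylinder of
$$
 X^{d+1}\longleftarrow\bigsqcup_{\dim Y=d}S(Y^\circ)\longrightarrow
 \bigsqcup_{\dim Y=d}Y^\circ .
$$
Using \ref{glue} $n$ times, we obtain
\begin{equation}\label{total}
 c_\G(X)\leq C\sum_{Y\bmod\G}\nu_Y\,w(|F_Y|).
\end{equation}
With $w=1$ this is Theorem \ref{thm1}. $\blacksquare$

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $K$ be given by \ref{thm1}. Then $K/\G$ has at most $CV$ cells and
dominates $X/\G$, which proves \ref{conj}.

A finite subgroup $F\leq\G$ embeds in $O(n)$. So it has a normal subgroup of
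index $\leq J$ which is a product of at most $n$ cyclic groups. Consequently
$BF$ has a model with at most $C(n,k)$ cells in each dimension $k$. It follows
that $E\G\times_\G K$ is homotopy equivalent to a complex with at most
$C(n,k)V$ cells in dimension $k$. This complex dominates
$E\G\times_\G X\simeq B\G$, which bounds the homology of $\G$. It also shows
that $\G$ is a retract of a group with at most $CV$ generators and relations.
Equating each generator with its image under the retraction gives a
presentation of $\G$.
\end{proof}

It remains to prove \ref{thm2}. From now on $n\geq4$ and the curvature lies in
$[-1,-a^2]$. We use the following results of Bowditch \cite{Bo}. A small group
is finite, or preserves the axis of a hyperbolic element which it contains, or
fixes a parabolic point. The stabilizer $P$ of a parabolic point $\xi$ is
finitely generated, has no hyperbolic elements, and acts cocompactly on each
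horosphere around $\xi$. The orbifold $X/\G$ has finitely many cusps and is
compact outside them.

\begin{lem}\label{cusp}
The group $P$ has a torsion-free normal subgroup of index $\leq m$.
\end{lem}

\begin{proof}
The displacement of each generator tends to zero along a ray towards $\xi$, so
$P$ is small. Let $F$ be the torsion subgroup of its normal nilpotent subgroup
of index $\leq m$. It is finite and normal in $P$. If the fixed set of $F$ has
dimension $k$, it meets a horosphere around $\xi$ in a closed $P$-invariant
copy of $\R^{k-1}$. So a torsion-free subgroup of finite index in $P$ has
cohomological dimension both $k-1$ and $n-1$. Hence $k=n$ and $F=1$.
\end{proof}

As in \cite{Ge1}, we remove only the parabolic thin part. Let
$$
 X_0=\{x\in X:d_\g(x)\geq\ep\textrm{ for all parabolic }\g\in\G\}.
$$
The quotient $X_0/\G$ is compact.

\begin{lem}\label{core}
(a) There is an equivariant retraction $\sigma:X\to X_0$ such that
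$d(x,\sigma x)\leq C\,d(x,X_0)$ whenever $d(x,X_0)\leq\ep/4$.

(b) Let $\ep_1=\ep/(2m)$. For $x\in X_0$, the group $\G_{\ep_1}(x)$ is finite
or preserves an axis, and it has an abelian subgroup of index $\leq2mJ$.
\end{lem}

\begin{proof}
(a) For $x\notin X_0$, the group $\G_{2\ep}(x)$ fixes a unique parabolic point
$\xi$, which is locally constant in $x$. When we move away from $\xi$ for time
$t$, the quantity $\sinh(ad_\g/2)$ is multiplied by at least $e^{at}$ for
every $\g$ fixing $\xi$, by comparison with curvature $-a^2$. Stop when the
least displacement of a parabolic element fixing $\xi$ equals $\ep$. The
endpoint $\sigma x$ lies in $X_0$ by the Margulis lemma. Initially this least
displacement is at least $\ep-2d(x,X_0)$, which gives the estimate and the
continuity along $\partial X_0$.

(b) Suppose that the group fixes a parabolic point. By \ref{cusp} it has a
torsion-free subgroup of index $\leq m$. This subgroup is generated by words
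of length $<2m$ in the given generators. They move $x$ by less than $\ep$, so
they are not parabolic, and hence they are trivial. Thus the group is finite.
Finite groups are covered by Jordan's theorem. If the group preserves an axis,
it has a nilpotent subgroup of index $\leq2m$ which embeds in
$\R\times O(n-1)$.
\end{proof}

Fix $0<r\leq\ep_1/12$, depending only on $n$ and $a$; how small it must be is
decided in the proof of \ref{thm2}(i). Choose a maximal family
$x_1,\ldots,x_\nu\in X_0$ whose orbits are at mutual distance $\geq r$, and
put
$$
 \omega_i=\#\{\g:d_\g(x_i)\leq1\}.
$$
By packing, at most $Ce^{nR}\omega_j$ elements move $x_j$ by $\leq R$. Hence
\begin{equation}\label{lip}
 \omega_i\leq Ce^{2n\,d(x_i,\G x_j)}\omega_j.
\end{equation}

The next lemma is the only place where we need $n\geq4$.

\begin{lem}\label{wide}
Let $Y\neq X$ be a stratum, let $h\geq1$, and let $S_h$ be the set of points
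at distance $h$ from $Y$. For every $x\in S_h$, some point of $S_h$ is at
distance at least $r_0=\ep/(10mJ)$ from $\G_Yx$.
\end{lem}

\begin{proof}
Suppose not. Projecting to $Y$ and to its closed $1$-neighborhood, we get
$r_0$-dense orbits of $\G_Y$ in $Y$ and in $S_1$. Since $Y$ is connected,
$\G_Y$ is generated by elements moving a point of $Y$ by at most $2r_0$, so it
is small. It has at most two limit points and is cocompact on $Y$. Hence
$\dim Y\leq1$, and the codimension $k$ of $Y$ is at least $3$.

Parallel transport identifies the normal spaces of $Y$ with $\R^k$. This gives
a representation $\G_Y\to O(k)$ and an equivariant surjection
$S_1\to S^{k-1}$, which is $3$-Lipschitz by Rauch's theorems. So $\G_Y$ has a
$3r_0$-dense orbit in $S^{k-1}$. Its image in $O(k)$ has an abelian subgroup
of index $\leq mJ$, which preserves a subspace of dimension $1$ or $2$. The
length of the projection to this subspace is a $1$-Lipschitz function from
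$S^{k-1}$ onto $[0,1]$, and it takes at most $mJ$ values on the orbit. This is
impossible, as $6r_0mJ<1$.
\end{proof}

\begin{prop}\label{moment}
There is $\lambda=\lambda(n,a)>0$ such that
$\sum_i\omega_i^\lambda\leq CV$.
\end{prop}

\begin{proof}
Let $D\geq2$ be a large constant, chosen below, and put $\delta=\ep/(2q\,m!)$.
Call $i$ {\it deep} if $\omega_i>L(D+3,\delta)$. If $i$ is not deep, the image
of $B(x_i,r/2)$ in $X/\G$ has volume bounded below in terms of $D$. These
images are disjoint, so such indices contribute at most $CV$ to the sum, once
$D$ and $\lambda$ are fixed.

A {\it mark} is a pair $(j,Y)$, where $Y=\Min(s)$ for a stable semisimple
$s\in\G_{2\ep}(x_j)$, and $d(x_j,Y)\geq D$. Its {\it parent} is the point at
distance $D$ from $x_j$ on the segment $[x_j,\pi_Y(x_j)]$. The mark is a
{\it child} of $i$ if its parent is within $3$ of $\G x_i$. By \ref{few}(b)
and packing, there is a constant $\mu$, independent of $D$, such that for each
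$j$ there are at most $\mu$ pairs consisting of an index $i$ and a child
$(j,Y)$ of $i$.

We show that a deep $i$ has many children. By \ref{norm}(a) there is
$\g\neq1$ with $d_\g\leq\delta$ on $B(x_i,D+3)$. Let $s=\g^k$, $k\leq q$, be
stable. Then $d_s\leq\ep/2$ on this ball, so $s$ is not parabolic. Also
$s^{m!}\neq1$, by \ref{norm}(b) and (A2). By \ref{cusp}, $s$ fixes no
parabolic point, and therefore $B(x_i,D+3)\subset X_0$. As $s$ is not a
reflection, $Y=\Min(s)$ has codimension at least $2$.

Choose $x$ with $d(x,x_i)\leq1$ and $h=d(x,Y)\geq1$, and put
$\phi=d(\cdot,\G_Yx)$. Let $t\in[0,r_0]$. Since $S_h$ is connected, \ref{wide}
gives $u\in S_h$ with $\phi(u)=t$, and after translating by $\G_Y$ we have
$d(u,x)=t$. Move $u$ a distance $D$ directly away from $Y$. The new point lies
in $X_0$, so it is within $r$ of some $gx_j$, and $(j,g^{-1}Y)$ is a mark.

Let $\pi$ be the projection to the closed $h$-neighborhood of $Y$. It shrinks
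paths at distance $\geq D-1$ from this neighborhood by the factor
$\cosh(a(D-1))$. Thus
$$
 d(\pi(gx_j),u)\leq\theta:=r/\cosh(a(D-1)).
$$
The $g$-translate of the parent is within $r$ of $\pi(gx_j)$, so the mark is a
child of $i$. The mark determines the coset $\G_Yg$, and hence the number
$\phi(\pi(gx_j))$, which is within $\theta$ of $t$. Since $t$ was arbitrary,
$i$ has at least $r_0/(2\theta)$ children.

Choose $D$ so that $r_0/(2\theta)\geq4\mu$. A child $(j,Y)$ of $i$ has
$d(x_i,\G x_j)\leq D+3$, so by (\ref{lip}) we can choose $\lambda$ such that
$\omega_i^\lambda\leq2\omega_j^\lambda$ for every child. Summing over the deep
indices and their children gives
$$
 4\mu\sum_{i\textrm{ deep}}\omega_i^\lambda\leq2\mu\sum_j\omega_j^\lambda .
$$
So the deep indices contribute at most half of the sum, which is finite.
\end{proof}

Put $k_i=1+\log\omega_i$. By \ref{moment},
\begin{equation}\label{logs}
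 \nu\leq\sum_ik_i^3\leq CV.
\end{equation}
The next two lemmas compress the generators and the relations near $x_i$. The
first is the usual argument with dissociated sets from additive combinatorics.

\begin{lem}\label{gens}
There is a set $\Sigma_i$ of at most $Ck_i$ elements, each moving $x_i$ by
$\leq12r$, such that every $\g$ with $d_\g(x_i)\leq6r$ is a word of length
$\leq Ck_i$ in $\Sigma_i$.
\end{lem}

\begin{proof}
Let $A$ be the abelian subgroup given by \ref{core}(b), and let
$B=\{\g\in A:d_\g(x_i)\leq12r\}$. From each left coset of $A$ which contains
an element moving $x_i$ by $\leq6r$, put one such element into $\Sigma_i$. It
is then enough to express the elements of $B$.

Add to $\Sigma_i$ a maximal family $\beta_1,\ldots,\beta_k\in B$ whose $2^k$
subproducts are distinct. By maximality, every element of $B$ is a quotient of
two subproducts. By packing, $B^2\subset\Phi B$ for a set $\Phi\subset A$ with
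$|\Phi|\leq C$. Since $A$ is abelian,
$2^k\leq|B^k|\leq|\Phi^{k-1}B|\leq k^C\omega_i$. Hence $k\leq Ck_i$.
\end{proof}

\begin{lem}\label{rels}
Let $\varphi$ be a homomorphism from a free group of rank $\leq k$ to a group
which has an abelian subgroup $A$ of index $\leq2mJ$. There is a subset of
$\ker\varphi$, of total length $\leq Ck^3$, whose normal closure contains
every element of $\ker\varphi$ of length $\leq k$.
\end{lem}

\begin{proof}
The group $\varphi^{-1}(A)$ has a Schreier basis of $k'\leq Ck$ words of
bounded length. Take the commutators of all pairs of them. In the
abelianization $\Z^{k'}$ of $\varphi^{-1}(A)$, the elements of $\ker\varphi$
of length $\leq k$ become vectors of norm $\leq k$. By Hadamard's inequality,
a maximal independent family of these vectors generates a subgroup of index
$\leq k^{k'}$ in the group generated by all of them. So at most
$k'(1+\log_2k)$ of them generate that group. Add the corresponding words.
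\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
Let $\mathcal G$ be the following graph on $\{1,\ldots,\nu\}$, with edges
labelled by elements of $\G$. It has an edge from $i$ to $j$ labelled $\g$
whenever $d(x_i,\g x_j)\leq3r$, and a loop at $i$ for each element of
$\Sigma_i$. The labels define a homomorphism $\pi_1(\mathcal G)\to\G$, and a
$\G$-cover $\tilde{\mathcal G}$ with vertices $(g,i)$. Map
$\tilde{\mathcal G}$ to $X$ by sending $(g,i)$ to $gx_i$, and edges to
geodesic segments, which have length $\leq12r$. Every point of $X_0$ is within
$r$ of a vertex. As $X_0$ is connected, so is $\tilde{\mathcal G}$, and the
homomorphism is onto.

We claim that its kernel is normally generated by loops with at most $\ell$
edges, where $\ell$ does not depend on $r$ as long as $r$ is small. In this
paragraph the constants are independent of $r$. Take a loop of
$\tilde{\mathcal G}$ and fill its image by a disc in $X$. Triangulate the disc
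so finely that $\sigma$ sends each triangle to a set of diameter $\leq r$. To
each inner vertex assign a vertex of $\tilde{\mathcal G}$ within $r$ of its
$\sigma$-image. To each boundary vertex assign the last vertex of the given
loop which it has reached. By \ref{core}(a), adjacent vertices are assigned
vertices at distance $\leq Cr$ in $X$. The $\sigma$-image of the segment
between two such vertices stays in a ball of radius $C'r$, so they are joined
by an edge path in a ball of radius $(C'+1)r$. In a shortest such path,
non-consecutive vertices are more than $3r$ apart. Its length is therefore
bounded, by packing. So the triangles cut the given loop into loops of bounded
length, and the claim follows.

We now fix $r$ so small that the claim holds and $12r(2\ell+1)\leq\ep_1$.

Let $\mathcal B\subset\mathcal G$ consist of the loops labelled by the sets
$\Sigma_i$, and of one edge from $i$ to $j$ for each adjacent pair $i\neq j$.
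The labels $\g,\g'$ of two edges from $i$ to $j\neq i$ satisfy
$d_{\g'\g^{-1}}(x_i)\leq6r$. Hence \ref{gens} gives a retraction
$\mathcal G\to\mathcal B$ which preserves labels, and sends each edge starting
at $i$ to a path of at most $Ck_i$ loops at $i$ followed by at most one edge.
So $\pi_1(\mathcal B)\to\G$ is onto, and its kernel is normally generated by
the images of the loops in the claim.

Let $\mathcal B_i$ be the subgraph of $\mathcal B$ spanned by the vertices
within $\ell$ steps of $i$. By packing and (\ref{lip}) it has at most $Ck_i$
edges. A loop from the claim which is based at $i$ is sent to a loop of length
$\leq Ck_i$ in $\mathcal B_i$. A breadth-first spanning tree gives a basis of
$\pi_1(\mathcal B_i,i)$ consisting of loops of length $\leq2\ell+1$, so this
group maps into $\G_{\ep_1}(x_i)$. By \ref{core}(b) and \ref{rels}, the
relations based at $i$ follow from true relations of total length
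$\leq Ck_i^3$.

Collapsing a spanning tree of $\mathcal B$, we obtain a presentation of $\G$
of length at most $C\sum k_i^3$. Now apply (\ref{logs}).
\end{proof}

For the torsion we use, as in \cite{BGSa}, a lemma of Gabber (see \cite{So}):
the order of the torsion subgroup of the cokernel of an integer matrix is at
most the product of the Euclidean norms of its non-zero columns. The device of
coning off axes is taken from \cite{JL}.

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
Part (i) and Gabber's lemma bound the torsion of $H_1(\G)$. The group
$H_1(X/\G)$ is the quotient of $H_1(\G)$ by the classes of the elliptic
elements \cite{Ar}. These have finite order, so the torsion of $H_1(X/\G)$ is
no larger.

Next we treat $H_k(X/\G)$ for $k\geq2$. Put $A_i=\G_{2r}(x_i)$, and let $U_i$
be the union of the $A_i$-translates of the open $r$-ball around $x_i$. For
fixed $i$ the sets $\g U_i$, $\g\in\G/A_i$, are disjoint, and all these sets
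together cover $X_0$. Let $\mathcal K$ be their nerve. By packing, at most $C$
of the sets meet a given $r$-ball. So $\mathcal K$ is a $\G$-CW complex of
bounded dimension with at most $C\nu$ orbits of simplices. By Gabber's lemma
and (\ref{logs}),
$$
 \log|H_k(\mathcal K/\G)_\tors|\leq CV.
$$
The map $\sigma$ and a partition of unity give a $\G$-map $X\to\mathcal K$.

Each infinite $A_i$ preserves an axis. Let $X^*$ be obtained from $X$ by
attaching a cone over every translate of these axes. In $X^*$, every finite
subgroup of $\G$ and every subgroup of an $A_i$ has a contractible fixed set;
for an infinite subgroup it is a single cone point. By equivariant obstruction
theory there is a $\G$-map $\mathcal K\to X^*$, and the composition
$X\to\mathcal K\to X^*$ is $\G$-homotopic to the inclusion. The space $X^*/\G$
is obtained from $X/\G$ by attaching cones over circles and intervals, so
$H_k(X/\G)\to H_k(X^*/\G)$ is injective for $k\geq2$. Hence $H_k(X/\G)$ embeds
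in $H_k(\mathcal K/\G)$, which gives the bound.

To pass to $H_k(\G)$, take $w(t)=1+\log t$. We claim that $c_\G(X)\leq CV$. In
(\ref{total}), the strata with $|F_Y|\leq m$ contribute at most $CV$. The
others lie in $X_0$, by \ref{cusp}. For such a stratum $Y$, assign to each
point $y_l$ of \ref{model} an index $j$ with $d(y_l,\G x_j)<r$. Then
$|F_Y|\leq\omega_j$. By \ref{few}(b) only boundedly many strata meet
$B(x_j,r)$, so by packing each $j$ is assigned at most $C$ times. These strata
thus contribute at most $C\sum k_j\leq CV$, and the claim follows.

Let $K$ be a dominating complex which realizes this bound. Consider the
spectral sequence of equivariant homology (\cite{Br}, VII.7), whose term
$E^1_{ij}$ is the sum of the groups $H_j(\G_e)$ over the orbits of $i$-cells
$e$. For $X$ it converges to $H_{i+j}(\G)$ and has $E^2_{i0}=H_i(X/\G)$.
Moreover $E^2_{ij}(X)$ is a direct summand of $E^2_{ij}(K)$.

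For $j\geq1$ and finite $F\leq\G$, the group $H_j(F)$ is killed by $|F|$, and
it has at most $C(n,j)$ generators by the proof of \ref{cor1}. So
$\log|E^2_{ij}(K)|\leq C(n,a,j)V$. The kernel of $H_k(\G)\to H_k(X/\G)$ is
filtered by subquotients of the groups $E^2_{k-j,j}(X)$ with $j\geq1$. It is
therefore finite, of order at most $e^{C(n,a,k)V}$, and the bound for $X/\G$
gives the bound for $\G$.
\end{proof}

Finally we count. A presentation of length $\leq t$ is described by its number
of generators and by a string of at most $2t$ symbols, each of which is a
generator, the inverse of a generator, or a separator. So there are at most
$(t+1)(2t+2)^{2t}$ such presentations. Taking $t=CV$, as \ref{thm2}(i) allows,
gives the first assertion of \ref{cor2}. By the Mostow--Prasad rigidity
theorem \cite{Mo,Pr}, isomorphic lattices of a rank one symmetric space other
than $\Hy^2$ are conjugate in its isometry group. This gives the second
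assertion. The lower bound for $L_n(V)$ stated in the introduction is the one
of \cite{BGLM}. $\blacksquare$

\end{document}
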